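# On the existence of contact circles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the existence problem for contact circles on closed manifolds of every dimension: $M$ carries one if and only if $TM\oplus\mathbb R$ admits a quaternionic structure. From dimension 7 on, every homotopy class of such structures is realized. In particular, a closed 7-manifold carries a contact circle if and only if it is spin, and all tori and homotopy spheres of dimension $4n-1$ carry contact circles.

## 1. Introduction and generalities

Contact circles are linear circles of contact forms. The notion is due to H. Geiges and J. Gonzalo [GG1], who proved that every closed orientable 3-manifold carries one [GG2]. M. Zessin [Z] showed that the dimension must be of the form $4n-1$, and found contact $p$-spheres on $\mathbb S^{4n-1}$ and on 3-Sasakian manifolds. Related triples of contact forms are constructed in [GT]. To my knowledge, no general existence theorem was known beyond dimension 3.

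In this paper we replace the condition on the dimension by a necessary and sufficient one. The plan comes from the existence theorem for a single contact structure, due to Borman, Eliashberg and Murphy [BEM]: reduce to holes of a universal shape, then fill them by means of a piece inserted beforehand. Their filling uses contactomorphisms, which do not preserve a linear family of forms, so both steps require different constructions here.

Several other ideas are borrowed. The role of products of a 3-manifold with a large ball is suggested by [CMP]. Gaining positivity by fast rotation is familiar from Engel structures [CPPP]. Our handles are those of Weinstein [W], taken in a linear family. The ampleness argument is a variant of that of Jovanovic and Zelenko [JZ].

Paragraphs 2 and 3 contain examples and local tools. In paragraph 4 we state the main theorems and prove the necessary part. Holes are filled in paragraphs 5 and 6 and produced in paragraph 7. Paragraph 8 constructs the piece to be inserted, and paragraph 9 finishes the proof. Paragraph 10 gives applications.

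For a complex-valued form $\gamma$ we write $\gamma_\theta=\operatorname{Re}(e^{-i\theta}\gamma)$.

**Definition 1.** A *contact circle* is a complex 1-form $\omega$ such that every $\omega_\theta$ is a contact form. A *formal contact circle* in dimension $2k+1$ is a pair $(\omega,\Omega)$ of a complex 1-form and a complex 2-form such that every $\omega_\theta\wedge\Omega_\theta^k$ is a volume form.

A contact circle gives the formal one $(\omega,d\omega)$. We orient manifolds so that these volume forms are positive. Multiplying $\omega$ by a positive function affects none of our statements.

In dimension $4n-1$, any pair $(\omega,\Omega)$ defines functions $v_\theta$ and vector fields $K_\theta$ by
$$v_\theta\,\mathrm{vol}=\omega_\theta\wedge\Omega_\theta^{2n-1},\qquad K_\theta\lrcorner\,\mathrm{vol}=(2n-1)\operatorname{Re}\omega\wedge\operatorname{Im}\omega\wedge\Omega_\theta^{2n-2}.$$
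When only $\omega$ is given, we take $\Omega=d\omega$. For a real 1-form $\tau$, adding $i\tau\wedge\omega$ to $\Omega$ replaces $v_\theta$ by
$$v_\theta+\tau(K_\theta).\tag{1}$$
In particular, $e^{if}\omega$ is a contact circle if $v_\theta+df(K_\theta)>0$ for all $\theta$.

**Definition 2.** The form $\omega$ is *admissible* if (1) is positive for some $\tau$ and all $\theta$.

The possible forms $\tau$ make up a convex set. So an admissible form determines a homotopy class of formal contact circles, which is invariant under homotopy through admissible forms.

## 2. Examples

Unless otherwise stated, $n\ge2$.

**Products.** Let $\Omega^{st}$ be the standard complex symplectic form on $\mathbb C^{2n-2}\ni\xi$. Put
$$\lambda=\tfrac12\Omega^{st}(\xi,d\xi),\qquad u=|\xi|^2,\qquad B_R=\{u\le R\}.$$
Let $\omega^u$ be a family of complex 1-forms on a 3-manifold $V$, and let $\zeta$ be a complex function of $u$ and of the point of $V$. Then $\omega=\lambda+\omega^u+u\,d\zeta$ satisfies
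$$\omega_\theta\wedge d\omega_\theta^{2n-1}=(2n-1)\,(\omega^u-u\,\partial_u\omega^u)_\theta\wedge d_V\omega^u_\theta\wedge d\lambda_\theta^{2n-2}.\tag{2}$$
For $\zeta=0$ this follows from $(2n-2)\,du\wedge\lambda_\theta\wedge d\lambda_\theta^{2n-3}=u\,d\lambda_\theta^{2n-2}$. To see that $\zeta$ does not contribute, write $\omega/u=\lambda/u+\eta$. Here $\lambda/u$ comes from $\mathbb S^{4n-5}$ and $\eta$ from the 4-manifold $V\times\mathbb R_+$, so the volume form involves $\eta$ only through $d\eta$.

Thus a compact path of contact circles on a compact $V$ gives a contact circle on the product, provided it is run through *slowly* as a function of $\log u$.

Suppose that $\zeta=0$ and that $\omega^u$ is a contact circle independent of $u$. We have $\lambda\wedge\bar\lambda\wedge d\lambda_\theta^{2n-3}=0$ for reasons of type. Hence the $V$-component of $K_\theta$ is a vector field $K$ spanning $\ker\omega^u$, independent of $\theta$. Moreover, $d\log u\wedge\lambda_{\theta'}\wedge d\lambda_\theta^{2n-3}$ has constant coefficients, so $d\log u(K_\theta)$ is independent of $\xi$.

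**A class of forms in dimension 3.** In coordinates $(x,y,t)$, let $\omega=e^{it}(\mu+i\,dy)$, with $\mu$ real and $\mu(\partial_x)>0$. We identify 3-forms with functions by means of $dx\wedge dy\wedge dt$. For $\varphi=\theta-t$,
$$\omega_\theta\wedge d\omega_\theta=\cos^2\!\varphi\;\mu\wedge(d\mu+dy\wedge dt)+\cos\varphi\sin\varphi\;dy\wedge d\mu+\sin^2\!\varphi\;\mu(\partial_x).\tag{3}$$
For $\mu=dx+\rho\,dy+\kappa\,dt$, the contact condition is therefore
$$1+\kappa_y-\rho_t+\kappa\rho_x-\rho\kappa_x>\kappa_x^2/4.\tag{4}$$
The simplest example is $e^{it}dz$, where $z=x+iy$.

An *axis* of a contact circle in dimension 3 is an oriented curve on whose tangent vectors $\omega$ is real and positive.

**Radial forms.** On $I\times\mathbb S^2\ni(x,\mathbf n)$, every $SO(3)$-equivariant $\mathbb R^3$-valued 1-form is
$$f(x)\,\mathbf n\,dx+g(x)\,d\mathbf n+h(x)\,\mathbf n\times d\mathbf n.$$
Its component along a unit vector $v$ has contact volume
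$$2fh\,\langle v,\mathbf n\rangle^2+(fh+gh'-hg')(1-\langle v,\mathbf n\rangle^2).$$
We call the form, and the contact circle given by its first two components, *radial* if $f>0$, $h>0$ and $f/h>(g/h)'$.

Two radial germs at the ends of $I$ can always be joined, by taking $f$ large. Any two ways of joining them are homotopic, since the conditions are convex in $(f/h,\,g/h,\,\log h)$. The line $\mathbf n=e_1$ with $x$ increasing and the line $\mathbf n=-e_1$ with $x$ decreasing are axes.

The form $dq+\frac12q\times dq$ near $0\in\mathbb R^3$ will be called a *cap*. It is radial both for $q=e^x\mathbf n$ and for $q=-e^{-x}\mathbf n$. So two caps can be joined by a radial *neck*, which gives a connected sum. For connected sums of contact spheres, compare [GG2].

**The cylinder.** Take $f=h=1$, $g=0$, and write $\mathbf n=(e^{it}\cos y,-\sin y)$. This *radial cylinder* has $\mu=\cos y\,dx+\sin y\cos y\,dt$.

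Let $\chi(y)$ be even, nondecreasing in $|y|$, zero exactly for $|y|\le1/10$, and equal to 1 for $|y|\ge1/5$. Put
$$F=1-\chi+\chi\cos y,\qquad \kappa^0=\chi\sin y\cos y.$$
Then $F(1+\kappa^0_y)-\kappa^0F_y>0$ away from the poles. By (3), the *flattened cylinder*
$$e^{it}(F\,dx+\kappa^0dt+i\,dy)$$
is a contact circle on $\mathbb R\times\mathbb S^2$. It equals $e^{it}dz$ for $|y|\le1/10$. Deforming $\chi$ linearly to 1 joins it to the radial cylinder.

## 3. Local deformations and handles

A pair $(\omega,\Omega)$ is a formal contact circle exactly when the form $\hat\Omega=ds\wedge\omega+\Omega$ on $\mathbb R\partial_s\oplus TM$ has all $\hat\Omega_\theta$ nondegenerate.

**Lemma 1.** *The space of complex 2-forms $\hat\Omega$ on a real vector space with all $\hat\Omega_\theta$ nondegenerate is empty unless the dimension is $4n$. In that case it has an equivariant deformation retraction onto $GL(4n,\mathbb R)/Sp(2n,\mathbb C)\simeq O(4n)/Sp(n)$.*

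**Proof:** Write $\operatorname{Im}\hat\Omega=\operatorname{Re}\hat\Omega(A\cdot,\cdot)$. The operator $A$ has no real eigenvalue. Let $J$ be $i$, resp. $-i$, on its generalized eigenspaces for the upper, resp. lower, half-plane. Then $J$ is a real polynomial in $A$ and depends continuously on $A$. The operators $(1-r)A+rJ$ therefore define skew forms, and they have no real eigenvalue. For $r=1$ we obtain a complex symplectic form. $\square$

A cobordism is called *formal* if it carries such a form $\hat\Omega$ inducing the given formal contact circles at its ends.

The next lemma is a case of the local flexibility of Gromov and Bär–Hanke [BH].

**Lemma 2.** *Let $\Gamma$ be a point or a compact curve. Let $\omega^r$, $0\le r\le1$, be contact circles near $\Gamma$, starting at $\omega$ and all equal to $\omega$ at the points of $\Gamma$. Then $\omega$ can be deformed through contact circles, in any neighbourhood of $\Gamma$, so as to equal $\omega^1$ near $\Gamma$. This also holds in compact families.*

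**Proof:** Take $\omega^{r\chi}$, where the cut-off function $\chi$ has small support, is 1 near $\Gamma$, and has $|d\chi|\operatorname{dist}(\cdot,\Gamma)$ small. The new term in the differential is $r\,d\chi\wedge\partial_r\omega^r$. It is small because $\partial_r\omega^r$ vanishes on $\Gamma$. $\square$

In dimension 3 the contact condition is linear in $d\omega$. So the lemma applies to the linear interpolation between any two contact circles that agree on $\Gamma$, and it changes nothing where they already coincide.

For instance, at a point of an axis choose a positive chart $q$ in which the axis is the $q_1$-axis and $\omega=dq_1+i\,dq_2$ at the origin. Any two such germs of charts are joined by linear interpolation. We can then *make $\omega$ a cap* at this point. This keeps the axis and works in families.

**Handles.** Write the points of $\mathbb H^n$ as $X+Y$, with $X\in\mathbb R^j\subset\mathbb R^n$ and $Y\perp\mathbb R^j$. For a unit imaginary quaternion $v$, put
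$$\eta_v=\tfrac12\langle v(X+Y),d(X+Y)\rangle-\tfrac32\,d\langle vX,Y\rangle.$$
This is linear in $v$. Its Liouville field is $Z_v=-X+\frac12Y+\frac32Y_v$, where $Y_v$ is the projection of $Y$ to $v\mathbb R^j$. Letting $v$ run through a great circle, we get a contact circle on every hypersurface transverse to all the $Z_v$.

Now $Z_v|X|^2=-2|X|^2$ and $Z_v|Y|^2\ge|Y|^2$. So we can attach a thin handle $\{|X|\le1,\ |Y|\le\epsilon\}$ to the hypersurface $\{|X|=1\}$ and round the corner. The new boundary has a contact circle, and the cobordism is formal.

For $j=1$, write $\mathbb H^n=\mathbb H\times\mathbb C^{2n-2}$ and $Y=(Y',\xi)$. On $X=\pm1$ the contact circle is $\lambda$ plus a cap, with $q=\mp Y'$. Here we use the handle
$$\{|X|\le1,\ |Y'|^2+\chi(u)\le\epsilon^2\},\tag{5}$$
where $\chi=0$ for $u\le R$, $\chi'>0$ for $u>R$, and $\chi(R+1)>\epsilon^2$. We round the corner $SO(3)$-invariantly, and independently of $\xi$ over $B_R$. Nothing changes for $u\ge R+1$, while over $B_R$ we obtain $\lambda$ plus a radial neck.

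**Lemma 3.** *In a manifold of dimension $4n-1\ge7$ with a contact circle, every embedded circle can be isotoped and framed so that surgery on it gives a manifold with a contact circle, the trace being formal.*

**Proof:** The distribution $D=\ker\omega$ satisfies $D+[D,D]=TM$, since every $d\omega_\theta|_D$ is non-zero. Embedded circles tangent to such a distribution satisfy the $h$-principle in dimension at least 4 [MP]. So we may assume that the circle $\Gamma$ is tangent to $D$.

Identify a neighbourhood of $\Gamma$ with a neighbourhood of the attaching circle of the model with $j=2$, preserving orientations, so that the two 1-forms agree at the points of $\Gamma$. Their differentials give two loops in the space $\mathcal O$ of all $\Omega$ that complete a fixed $\omega$ to a positive formal contact circle.

By Lemma 1, $\mathcal O$ is, up to homotopy, the fibre of a fibration of $SO(4n)/Sp(n)$ over the 4-connected Stiefel manifold $V_2(\mathbb R^{4n-1})$. So $\mathcal O$ is connected, and $\pi_1\mathcal O=\mathbb Z/2$ is generated by a loop of rotations. After changing the framing of $D/T\Gamma$ if necessary, the two loops are homotopic.

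Every 2-form along $\Gamma$ is, along $\Gamma$, the differential of a 1-form with coefficients linear in the normal coordinates. So the homotopy is realized by germs of contact circles that agree on $\Gamma$. A last linear interpolation reaches the model. Apply Lemma 2 and attach the handle. $\square$

## 4. Contact circles in dimension $4n-1$

**Theorem 1.** *A closed manifold $M$ carries a contact circle if and only if $TM\oplus\mathbb R$ admits the structure of a quaternionic vector bundle.*

**Proof (necessary part):** Apply Lemma 1 to $ds\wedge\omega+d\omega$. $\blacksquare$

This includes the non-existence in dimension $4n+1$ proved in [Z]. In dimension 3 the converse is [GG2]. In the other dimensions it follows from Lemma 1 and the next theorem.

**Theorem 2.** *On a closed manifold of dimension $4n-1\ge7$, every formal contact circle is homotopic to a contact circle.*

For the proof we fix the following smooth functions.

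- $N$ is nondecreasing, equal to 0 on $(-\infty,-\frac12]$ and to 1 on $[\frac12,\infty)$.
- $c$ has values in $[0,1]$, has support in $(-1,1)$, and equals 1 on $[-\frac12,\frac12]$. It is the square of a smooth function, so $c'^2\le4C_0c$ for some $C_0$.
- $b(u)=\frac12c(2u)$.
- $m(y)=m_0(y/w)$, where $m_0\ge0$ has support in $(0,1)$.

The function $m_0$ and small numbers $0<a\ll w$ will be chosen in paragraph 7. Put $\alpha=dz+\lambda$.

**Definition 3.** A *hole* is an embedded box $Q=\{|x|\le3,\ |y|\le2w,\ |s|\le3,\ u\le2\}$ on which, up to a positive factor, $\omega$ equals $\omega^*$ or $i\omega^*$, where
$$\omega^*=\alpha+a\big(is\,dz+c(x)\,m(y)\,b(u)\,N(s)\,dy\big).$$

## 5. A deformation in dimension 3

On $V_0=\{|x|\le2,\ |y|\le w,\ |t|\le a\}$ consider
$$\omega^\sigma=e^{it}\big(dz+\sigma a\,c(x)\,m(y)\,N(t/a)\,dy\big),\qquad0\le\sigma\le1.$$
By (4), these are contact circles near $\partial V_0$, and $\omega^0$ is one everywhere.

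On the sphere of the flattened cylinder put $r=\sqrt{y^2+t^2}$. For small $\delta$, let $\Sigma_\delta$ be the complement of the disc $\{r<\delta\}$. Let $\Psi(y)$ be zero for $y<0$ and for $y\ge4\delta$, constant on $(0,\delta]$, and smooth and nonincreasing for $y>0$. On $P=[0,\ell]\times\Sigma_\delta$ put
$$\omega^P=e^{it}(F\,dx+\kappa\,dt+i\,dy),\qquad\kappa=\kappa^0(y)-\Psi(y)\,\partial_t\big(N(2t/\delta)\big).\tag{6}$$
This formula is smooth for $r>\delta/4$, and it defines a contact circle by (4).

**Proposition 1.** *Let $w$ be small in terms of $m_0$, and let $a\le w$. There are $\ell,\delta,\Psi$ and a way of making $\omega^0$ and $\omega^P$ caps, at the origin $o\in V_0$ and at a point $o'\in P$, with the following property. For any radial neck joining the caps, the contact circle on $V_0\#P$ is the origin of a path of contact circles $\tilde\omega^\sigma$, $-1\le\sigma\le1$, equal to $\omega^P$ near $\partial P$ and to $\omega^{\max(\sigma,0)}$ near $\partial V_0$.*

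**Proof:** We pull the tube missing from $P$ through $V_0$, and then let it absorb the change of the boundary values. Families of manifolds obtained by moving necks are trivialized by isotopies fixed near the boundary.

*Step 1: moving an axis.* First use the whole flattened cylinder $\hat P=[0,\ell]\times\mathbb S^2$. Take $o'=(\ell/2,-e_1)$. Both $o$ and $o'$ lie on axes, and we use these axes to make the caps. We claim that the contact circle on $V_0\#\hat P$ and the axis $[0,\ell]\times\{e_1\}$ can be deformed together, relative to the boundary, until the manifold contains the part $|x|\le5/4$ of $(V_0,\omega^0)$, with the axis running through it along $y=t=0$.

If $\ell$ is large, an interpolation varying slowly with $x$ makes the middle of $\hat P$ a radial cylinder. Cut off the two end pieces and close the middle radially with two caps, centred at $p_-$ and $p_+$. This gives a 3-sphere $S$, in which the lines $\mathbf n=\pm e_1$ form a closed axis.

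In $V_0\#S$, this circle and the $x$-axis of $V_0$ join to form one axis $\Gamma$. It comes from $x=-2$, enters the neck, passes $p_-$ and then $p_+$, leaves the neck, and goes on to $x=2$.

Given two points of $\Gamma$, we can make the form a cap at each, and replace the centres of the caps by radial pieces leading to the two end pieces. This works in families, and the arc of $\Gamma$ between the points extends to an axis joining the two ends. For the present $p_\pm$ it gives back $V_0\#\hat P$, up to radial homotopy. We apply this operation to the following family.

1. Slide $p_-$ backwards and $p_+$ forwards along $\Gamma$, to the points $x=\mp3/2$ of $V_0$.
2. Slide $o'$, with its cap and neck, along the closed axis of $S$ to the centre of the second cap.
3. The form on a ball containing the summand $S$ is now radial. Deform it radially to the cap at $o$.
4. Undo the deformation that made $\omega^0$ a cap at $o$.

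This proves the claim. All radial necks are homotopic, so the initial choice of neck is immaterial.

*Step 2: removing the tube.* Parametrize the moving axis by $x\in[0,\ell]$, and put $G(x)=\omega(\partial_x)>0$. Choose tubular coordinates $(x,y,t)$, positively oriented, with $\omega(\partial_y)=iG$ and $\omega(\partial_t)=0$ along the axis. These conditions on the framing are convex. So we can take the given coordinates, with $G=1$, at the initial time and near the ends of the axis. At the final time we can take those of $V_0$, up to a translation in $x$, near $|x|\le1$.

By Lemma 2 we may assume that $\omega=G(x)e^{it}dz$ for $r\le6\delta$ at all times, for some $\delta>0$. Nothing changes in the places just listed. We also take $6\delta<\min(a,1/10)$, with $[0,6\delta]$ disjoint from the support of $m$.

For any $\Psi$, remove $\{r<\delta\}$ and replace $Ge^{it}dz$ by $G\omega^P$. This gives $\tilde\omega^\sigma$ for $\sigma\le0$. The factor $G$ near $\partial P$ is divided out at the end of the proof.

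*Step 3: changing the boundary values.* We work in the part $|x|\le1$, $r\ge\delta$ of $V_0$. Let $\hat N(y,t)$ equal $N(2t/\delta)$ for $y\le4\delta$ and $N(t/a)$ for $y\ge5\delta$, and be a convex combination of these, depending on $y$, in between. Choose a smooth $g(y)\ge\max_t\hat N_t$ with $\int_0^wg\le(12+w/a)\max N'$. Put $I=a\int m$ and
$$\Phi(y)=a\Big(\int_y^wm\Big)\exp\Big(2C_0I\int_y^wg\Big)\qquad(y\ge3\delta).$$
The exponent is at most $26\,C_0w^2\max m_0\max N'$, which is less than $\log2$ for small $w$. Hence $\Phi\le2I$, and
$$-\Phi'-am\ \ge\ 2C_0I\,g\,\Phi\ \ge\ C_0\Phi^2\hat N_t.\tag{7}$$
Extend $\Phi$ smoothly so that it vanishes for $y\le2\delta$.

For $\sigma\ge0$ define $\tilde\omega^\sigma=e^{it}(\mu+i\,dy)$ by
$$\mu=dx-\Psi\hat N_t\,dt+\sigma c(x)\big(-\Phi\hat N_t\,dt+a\,m(y)N(t/a)\,dy\big).$$
It equals $\omega^\sigma$ near $\partial V_0$, and it is unchanged near the tube and near $|x|=1$. Since $\Psi m=0$, condition (4) reads
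$$1+\big(-\Psi'+\sigma c\,(-\Phi'-am)\big)\hat N_t>\tfrac14\sigma^2c'^2\Phi^2\hat N_t^2.$$
For $y\ge3\delta$ this follows from (7), and for $y\le2\delta$ it is clear. On $[2\delta,3\delta]$ it holds if we choose $-\Psi'$ large there. $\square$

## 6. Filling a hole

**Proposition 2.** *Let $w$ be as in Proposition 1, and let $a$ be small enough. There is $L$ with the following property. Suppose that an admissible form has a hole with form $\omega^*$ and, disjoint from it, a copy of $(P\times B_L,\lambda+\omega^P)$. Then there is a formal cobordism with a single 1-handle to an admissible form that is unchanged outside these two sets and is a contact circle on their connected sum.*

The same then holds with both forms multiplied by $i$.

**Proof:** *Step 1: making room in the variable $u$.* Consider forms $\lambda+A\,dz$, where $A(z,s,u)$ is a real-linear endomorphism of $\mathbb C$. By (2), such a form is a contact circle wherever
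$$\min_{|v|=1}\operatorname{Im}(\bar v\,A_sv)>\|A-uA_u-1\|\,\|A_s\|.\tag{8}$$
Write $\mathsf y$ for the endomorphism $v\mapsto\operatorname{Im}v$. The expression $\operatorname{Im}(\bar v\,A_sv)$ is $1$ for $A_s=i$, and it is $-(\operatorname{Im}v)^2$ for $A_s=\mathsf y$. The hole is given by $A^*=1+a(is+c\,m\,b\,N\mathsf y)$.

Let $\sigma(u)\in[0,1]$ equal 1 for $u\le\frac12$ and vanish for $u\ge u_0$, where $u_0<u_1<1$. Let $\vartheta(u)\in(0,1]$ equal $1-u$ for $u\le u_1$. Suppose that $|\vartheta'|\le1$ and $|\vartheta\sigma'|\le1$. Define $A$ for $|s|\le3/2$ by
$$A\,dz=dz+\vartheta(u)\,(\omega^{\sigma(u)}-dz),\qquad t=as.$$
Let $A=A^*$ for $|s|\ge2$, and let $A$ be affine in $s$ on the two remaining intervals.

Then $A-uA_u-1=O(a)$, uniformly in all these choices. For $|s|\le3/2$ we have
$$A_s=a\vartheta\,\big(i+\sigma cmN'\mathsf y+O(a)\big).$$
On $[3/2,2]$ we have
$$A_s=2a\big((2-\tfrac32\vartheta)\,i+(b-\vartheta\sigma)\,cm\,\mathsf y+O(a)\big),$$
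and $b\le\vartheta\sigma$. On $[-2,-3/2]$ the same formula holds without the $\mathsf y$-term.

So, outside the support of $\sigma cmN'$, the derivative $A_s$ is non-zero and lies in a fixed convex cone on which the left side of (8) is comparable to $\|A_s\|$. Thus (8) holds there for small $a$. By convexity we can smooth the corners in $s$. We can also interpolate back to $A^*$ by a cut-off function of $(z,u)$ equal to 1 near $\{|x|\le2,|y|\le w,u\le1\}$.

The new form agrees with $\omega^*$ near $\partial Q$. The linear homotopy between the two is $C^1$-close to $\alpha$ on each slice $s=\text{const}$. So it has $ds(K_\theta)>0$ and is admissible.

On $V_0\times B_{u_1}$ the new form is $\lambda+u\,dz+(1-u)\omega^{\sigma}$. Divide by $1-u$, and take $\xi/\sqrt{1-u}$ as the new variable $\xi$. The form becomes
$$\lambda+u\,dz+\omega^{\sigma(u)}.\tag{9}$$
It is now defined on $V_0\times B_L$, with $L$ as large as we wish. In the new variable, $\sigma$ may be any function that is 1 for $u\le1$ and decreases slowly in $\log u$ to 0.

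*Step 2: filling.* Take $1\ll R_1\ll R_2\ll R_3\ll L$, with $\sigma=0$ for $u\ge R_1$. Going inwards, modify $(V_0\sqcup P)\times B_L$ as follows.

- Between $L$ and $R_3$, replace $u\,dz$ by $u\,d\zeta$. Here $\zeta$ differs from $z$ only near $o$, and for $u\le R_3$ it is independent of $u$ and vanishes near $o$. Put $\zeta=0$ on $P$.
- Between $R_3$ and $R_2+1$, slowly make the two forms caps at $o$ and $o'$.
- Attach the handle (5) with $R=R_2$. Over $B_{R_2}$ the manifold is now a product with $V_0\#P$.
- Between $R_2$ and $R_1$, run slowly through $\tilde\omega^\sigma$ for $-1\le\sigma\le0$, keeping the terms $\lambda+u\,d\zeta$.
- For $u\le R_1$, use $\lambda+u\,d\zeta+\tilde\omega^{\sigma(u)}$.

By (2) the result is a contact circle, and it has the required values near the boundary.

To see that the cobordism is formal, replace $\sigma(u)$ by $r\sigma(u)$, $0\le r\le1$, both in (9) and in the last item. This gives homotopies at the two ends of the cobordism, which agree near its side boundary. For $r=0$ the construction consists of homotopies of contact circles and the handle (5), so the cobordism is formal. Homotopy extension gives the same for $r=1$. $\square$

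## 7. Walls and holes

A complex 1-form $\beta$ on a $(4n-2)$-manifold is *$\varepsilon$-regular* if, for some volume form,
$$\operatorname{Re}\beta\wedge\operatorname{Im}\beta\wedge d\beta_\theta^{2n-2}=(1+e_\theta)\,\mathrm{vol},\qquad|e_\theta|<\varepsilon<1.$$
Multiplication by $e^{if}$ preserves this property. On $W\times\mathbb R$, a form $e^{i\varphi}\beta$ is then admissible. By (1), it is a contact circle where $\partial_s\varphi>0$. We now show that a little positive rotation near the boundary suffices to concentrate any amount of negative rotation in holes of one fixed shape.

**Proposition 3.** *For every $T>0$ there are $m_0,w,a$ as in Proposition 2, and $\varepsilon>0$, with the following property. Let $\beta$ be $\varepsilon$-regular on a compact manifold $W$. Let $\varphi$ be a function on $W\times[0,T]$ that equals $s$ near $W\times\{0\}$ and near $\partial W\times[0,T]$, and has $\partial_s\varphi=1$ near $W\times\{T\}$. Then $e^{i\varphi}\beta$ is homotopic through admissible forms, relative to the boundary, to a form that is a contact circle outside finitely many disjoint holes.*

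**Proof:** The constants will be chosen in the order $m_0,w,a,\varepsilon$.

*Step 1: charts.* Two real skew forms, the first nondegenerate, can be written as $\sum dx_j\wedge dy_j$ and $\sum A_{jk}\,dx_j\wedge dy_k$, with $A$ determined up to similarity [Th]. Apply this to $d\beta$ on $\ker\beta$. For small $\varepsilon$, the characteristic polynomial of $A$ is close to $(X^2+1)^{n-1}$. A real Jordan form with small nilpotent part is then close to the standard complex structure.

So, given $a$, we can choose $\varepsilon$ such that every point has a coordinate neighbourhood, or *patch*, with smooth frames $e_p:\mathbb C^{2n-2}\to\ker\beta_p$ for which $\Omega^p=e_p^*d\beta$ is $a^2$-close to $\Omega^{st}$. The same patches serve for $e^{if}\beta$, after a rotation of the frames.

Let $\iota_p:\mathbb C\to T_pW$ be a smooth right inverse of $\beta_p$. For small $\varrho$ put
$$\phi_p(z,\xi)=p+\varrho\,e_p\xi+\varrho^2\iota_p\big(z+q_p(\xi)\big).$$
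By Taylor's formula, $\varrho^{-2}\phi_p^*\beta$ tends to $dz+dq_p$ plus a form bilinear in $(\xi,d\xi)$ as $\varrho\to0$. Choose the quadratic form $q_p$ to cancel the symmetric part. The limit is then $dz+\frac12\Omega^p(\xi,d\xi)$.

Call $\{|x|,|y|\le4,\ u\le3\}$ the *box* and $\{|x|,|y|\le\frac12,\ u\le\frac14\}$ the *core*. If the images of the box under $\phi_p$ and $\phi_{p'}$ meet, the same expansion shows that $\phi_p^{-1}\phi_{p'}$ is $C^\infty$-close to a map
$$(z,\xi)\mapsto\big(z+z_0-\tfrac12\Omega^p(\xi_0,\xi),\ \xi+\xi_0\big).$$
Here $(z_0,\xi_0)$ is bounded in terms of $n$. These maps preserve volume and the fields $\partial_x,\partial_y$.

Given a compact subset of a patch, take a maximal family of its points whose images of a fixed small box are disjoint. The corresponding cores cover the subset. Comparing volumes, each box meets a bounded number of the others. So the boxes fall into $k_0=k_0(n)$ families of disjoint boxes. For small $\varrho$ we have $\beta=\alpha+O(a^2)$ in $C^2$ in each chart. Here and below we omit the factor $\varrho^2$.

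Put $S=20k_0+10$ and $\Lambda=2(4n-1)S$. Choose $m_0$ with $\bar m:=\frac16\int m_0=2\Lambda$.

*Step 2: the condition to first order.* For a complex 1-form $\gamma$ in the variables $(z,\xi,s)$ and a unit vector $v$ of the $z$-plane, put
$$\mathcal Q(\gamma)(v)=\operatorname{Im}\big(\bar v\,d\gamma(\partial_s,v)\big).$$
The term of first order in $a$ of the contact volume of $(\alpha+a\gamma)_\theta$ is $(2n-1)a\,dz_\theta\wedge d\gamma_\theta\wedge d\lambda_\theta^{2n-2}$. So, up to a positive constant, this volume is
$$a\,\mathcal Q(\gamma)(ie^{i\theta})+O(a^2).\tag{10}$$
Exact forms and combinations of $d\xi,d\bar\xi$ do not contribute to $\mathcal Q$. For real $\rho$ we have $\mathcal Q(i\rho\,dz)=\rho_s$ and $\mathcal Q(\rho\,dy)=-\rho_s(\operatorname{Im}v)^2$.

*Step 3: a small negative rotation.* Let $0\le E\le1$ be a function with compact support in a patch, and put
$$\psi=s-\Lambda E\,N(s-S+1),\qquad 0\le s\le S.$$
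We claim that $e^{ia\psi}\beta$ can be deformed, near $\operatorname{supp}E$ and away from $s=0,S$, into a contact circle outside holes.

Cover $\operatorname{supp}E$ as in Step 1. Use each box twice: once with its chart, and once with the chart composed with $(z,\xi)\mapsto(iz,e^{i\pi/4}\xi)$. The second chart multiplies $\alpha$ by $i$, and we divide all forms by $i$ when we use it. Give the resulting $2k_0$ families the time intervals $[s_0-4,s_0+6]$, for $s_0=5,15,25,\dots$ Starting from $\gamma=i\psi\beta$, we add forms to $\gamma$ one family after another.

Consider one box, and translate $s$ so that $s_0=0$. During its time interval,
$$\gamma=is\alpha+\gamma^{old}+O(a^2).$$
Here $\gamma^{old}$ consists of a constant multiple of $\alpha$ and the forms left by the earlier families. By (11) below, it is independent of $s$ and bounded in $C^3$ in terms of $n$.

For $y_k=6wk$ with $|y_k|\le2$, put
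$$\zeta_k=\int_0^x\gamma^{old}(\partial_x)\big|_{y=y_k}dx+(y-y_k)\,\gamma^{old}(\partial_y)\big|_{y=y_k}.$$
For $|y-y_k|\le3w$, the form $\gamma^{old}-d\zeta_k$ is $O(w)$ on the $z$-plane. Let $Q_k$ be the translate of $Q$ by $y_k$. Let $\chi_k$ equal 1 near $Q_k$, have support in $\{|x|<4,\ |y-y_k|<3w,\ |s|<4,\ u<3\}$, and satisfy $|\partial_s\chi_k|\le2$. Put $\hat m(y)=\sum_km(y-y_k)$. We add
$$-\sum_k\Big(d(\chi_k\zeta_k)+\chi_k\,(\gamma^{old}-d\zeta_k+is\lambda)\Big)+c(x)\,b(u)\,\hat m(y)\,N(s)\,dy.$$
The sum changes $\mathcal Q$ by $O(w)$. The last term changes it only inside the $Q_k$. Near $Q_k$ we now have $\alpha+a\gamma=\omega^*+O(a^2)$.

Next we remove the oscillation of $\hat m$, which on $[-1,1]$ is $6w$-periodic with mean $\bar m$. The function
$$\zeta=c(x)\,b(u)\,c(y/2)\int_{-1}^yc\,(\hat m-\bar m)$$
satisfies $d\zeta=c(x)b(u)c(y)(\hat m-\bar m)\,dy+O(w)$ on the $z$-plane. We add
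$$N(s-5)\,c(x)\,b(u)\,\big(\bar m\,c(y)-\hat m(y)\big)\,dy-N'(s-5)\,\zeta\,ds.$$
Its contribution to $\mathcal Q$ is
$$N'(s-5)\,c(x)\,b(u)\,(1-c(y))\,\hat m\,(\operatorname{Im}v)^2+O(w).$$
After its time interval, the box has thus left behind the form
$$\bar m\,c(x)\,c(y)\,b(u)\,dy.\tag{11}$$

Finally, multiply all the forms (11) by $1-N(s-S+1)$. Each of them then contributes a nonnegative term to $\mathcal Q$, up to an error that tends to 0 with $\varrho$. On a core, the two charts together contribute
$$\Lambda N'\,\big((\operatorname{Im}v)^2+(\operatorname{Re}v)^2\big)=\Lambda N'.$$
This compensates the term $-\Lambda EN'$ coming from $\psi$.

Choose $w$ so small that Proposition 1 applies and the terms $O(w)$ are less than $1/4$. Then, for small $a$ and $\varrho$, we have $\mathcal Q(\gamma)\ge1/2$ outside compact subsets of the interiors of the $Q_k$. The form
$$e^{ia\psi}\beta+a(\gamma-i\psi\beta)$$
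is unchanged outside the boxes. In each chart it is $\alpha+a\gamma+O(a^2)$ in $C^1$, with constants depending only on $n$ and $w$. Cut off its $O(a^2)$ difference from $\omega^*$ near each $Q_k$, so that the $Q_k$ become holes.

For small $a$, (10) shows that the result is a contact circle outside the holes. The linear homotopy to it has $ds(K_\theta)>0$, so it is admissible. This proves the claim. We also take $a$ so small that Proposition 2 applies and $a_1:=(4n-1)Sa<T$.

*Step 4: iteration.* Since $\dim W=4n-2$, a compact subset of the interior is covered by $4n-1$ families of disjoint patches. Take a partition of unity and apply Step 3 to these families in succession. Thus, for any compactly supported $E$ with $0\le E\le1$, we can change the phase by $a_1-2a_1E$ at the cost of holes near $\operatorname{supp}E$.

Choose such functions $E_1,\dots,E_k$, with $E_{j-1}=1$ near $\operatorname{supp}E_j$ and $a_1\sum E_j\ge T-\varphi(\cdot,T)$. For small $\epsilon>0$ put $r_1=a_1$, and $r_j=\epsilon+(a_1-\epsilon)E_{j-1}$ for $j\ge2$. The function $r_j$ is positive and equals $a_1$ near $\operatorname{supp}E_j$. So we can successively change the phase by $r_j-2a_1E_j$, letting it simply increase away from $\operatorname{supp}E_j$.

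The total change is at most $a_1+k\epsilon-a_1\sum E_j$, which is less than $\varphi(\cdot,T)$. A last increase of the phase reaches $\varphi(\cdot,T)$. Near $\partial W$ the phase is an increasing function of time alone, so we can reparametrize time to make it equal to $s$. Any two phases with the same boundary values are linearly homotopic, which finishes the proof. $\square$

We now explain how the regions $W\times[0,T]$ arise. A *wall* is a compact hypersurface $W$ with boundary, with a collar $W\times(-\eta,\eta)\ni(p,t)$ on which $|dt(K_\theta)-1|<\varepsilon$. Then $\omega|_W$ is $\varepsilon$-regular.

A *cut function* is a function that is smooth off finitely many disjoint walls, smooth up to each side of them, and smooth across them outside compact subsets of their interiors. We call these subsets its *jump sets*. Inequalities for its differential are meant on both sides of a wall.

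**Lemma 4.** *Let $f$ be a cut function. Let $\chi:W\to[0,1]$ have compact support in the interior and equal 1 near the jump set. Suppose that on the collar*
$$\eta\,|d\chi(K_\theta)|<dt(K_\theta),\qquad v_\theta+df(K_\theta)>\frac{3T}{2\eta}\,dt(K_\theta).\tag{12}$$
*Then $e^{if}\omega$ can be replaced in the collar by a smooth form that is a contact circle outside a region of the type in Proposition 3. This form is obtained from $\omega$ by an admissible homotopy and multiplication by $e^{ig}$, with $g$ real and smooth.*

**Proof:** Let $\psi_0(t)$ be odd and nondecreasing, equal to $t$ near $\pm\eta$ and to 0 on $[-\eta/3,\eta/3]$. Put
$$\psi=(1-\chi)t+\chi\psi_0,\qquad\pi(p,t)=(p,\psi),\qquad T'=3T/2\eta.$$
Take the form $e^{i(f\circ\pi+T'(t-\psi))}\pi^*\omega$. By (1), its contact volumes are
$$\psi_t\,\big(v_\theta+df(K_\theta)-T'dt(K_\theta)\big)+T'\big(dt-(\psi_0-t)\,d\chi\big)(K_\theta),$$
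with $v_\theta$, $df$ and $K_\theta$ taken at $\pi(p,t)$. They are positive by (12).

On $\{\chi=1\}\times[-\eta/3,\eta/3]$, replace $f\circ\pi$ by a smooth interpolation between the two one-sided values of $f$, constant in $t$ near both ends. In the variable $s=T'(t+\eta/3)$, this gives the required region over a neighbourhood of the jump set.

The linear homotopy from the identity to $\pi$ pulls $\omega$ back to forms with $dt(K_\theta)>0$. These are admissible. $\square$

## 8. Construction of a reservoir

Each hole uses up one copy of $P\times B_L$, and the number of holes will depend on what we have inserted in $M$. So we need one compact piece that supplies any number of copies. We also need a wall around it whose constant $T$ does not depend on $P$ and $L$.

**Proposition 4.** *There is $T>0$ with the following property. For all $P$ and $L$ there is a compact contractible manifold $\mathcal R$ with a product contact circle, together with compact sets $U\subset\operatorname{int}\mathcal N$ and $\mathcal N\subset\operatorname{int}\mathcal R$, such that:*

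*i) for every $k$, a deformation through contact circles supported in $U$ produces $k$ disjoint copies of $(P\times B_L,\lambda+\omega^P)$;*

*ii) there is a cut function $f_0$, compactly supported in $\operatorname{int}\mathcal R$ and zero near $U$, with $df_0(K_\theta)\ge0$ on $\mathcal N$ and $df_0(K_\theta)>0$ near $\partial\mathcal N$;*

*iii) $f_0$ has a single wall, whose collar misses $U$. On this collar $dt(K_\theta)=1$ for a suitable volume form, and (12) holds with $f=0$, for some $\chi$ equal to 1 near the jump set of $f_0$.*

**Proof:** Let $(r,\vartheta)$ be polar coordinates in the $(y,t)$-plane. Put $\nu=\rho(r)\,d\vartheta$, where $\rho=0$ for $r\ge\delta$ and $\rho=-\Lambda' e^{-1/(\delta-r)}$ for $r<\delta$. Write $d\nu=\Delta\,dy\wedge dt$. Then $\Delta\ge0$, and $|\nu|\le C\Delta$ on $\Sigma_{3\delta/10}$ with $C$ independent of $\Lambda'$.

With $\kappa$ as in (6) and $e=F\,dx+\nu$, the form
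$$\lambda+e^{it}(e+\kappa\,dt+i\,dy)$$
is a contact circle on $\mathbb R\times\Sigma_{3\delta/10}\times\mathbb C^{2n-2}$. We take for $\mathcal R$ the product of a long interval, the disc $\Sigma_{3\delta/10}$ and a large ball.

*i)* Choose cut-off functions with values in $[0,1]$ as follows.

- $h_1(r)$ is 1 on $\Sigma_{3\delta/4}$ and 0 near $\{r\le\delta/2\}$.
- $h_2(x)$ has support in the interior of an interval $J$ and is 1 on an interval longer than $\ell$.
- $h_3(u)$ is nonincreasing, is 1 for $u\le L$, and has support in $\{u<2L\}$.

For real $k\ge1$ put $h=1-(1-k^{-1/2})h_1h_2h_3$ and $G=h^{-2}$. Consider
$$\lambda+e^{it}(\mu+i\,dy),\qquad\mu=Ge+\kappa\,dt.$$
This deformation has support in $U=J\times\Sigma_{\delta/2}\times B_{2L}$. On $\{h_2=1\}\times\Sigma_\delta\times B_L$ it is $\lambda+\omega^P$ in the coordinate $kx$, so it contains $k$ copies of $P\times B_L$.

We check the contact condition by (2) and (3). Since $e\wedge dt\wedge\mu=0$, the derivative in $u$ contributes
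$$-uG_u\big(G\Delta+F(1+\kappa_y)\big)\cos^2\varphi\ \ge0.$$
So it suffices to fix $u$. On $\Sigma_\delta$ we have merely reparametrized $x$. For $r\le\delta$ put $\Theta=|\nabla h_1|+|\nu|\,|h_2'|$. Then
$$\mu\wedge(d\mu+dy\wedge dt)\ge h^{-4}\big(\Delta+h^2-2|\kappa|\Theta\big),\qquad|dy\wedge d\mu|\le2h^{-3}\Theta,\qquad\mu(\partial_x)=h^{-2}.$$
Hence (3) is positive if $\Delta\ge\Theta^2+2|\kappa|\Theta$. We achieve this by first taking $\Lambda'$ large, and then $J$ long and $h_2'$ small.

*ii)* Let $J'$ be $J$ enlarged by 10 at each end, and put $O=J'\times\Sigma_{\delta/3}$. The kernel of the 3-dimensional form is spanned by
$$K=\partial_t-\frac{\kappa+\nu(\partial_t)}{F}\,\partial_x,\qquad\nu(\partial_t)=\rho\,y/r^2.$$
Along each orbit $y$ is constant and $x$ is monotone. Indeed, for $|y|>1/10$ the $\partial_x$-component is a non-zero constant, and for $|y|\le1/10$ it is zero or has the sign of $y$.

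Make $\rho$ more negative on $\{r<2\delta/5\}$, keeping $\rho'\ge0$. We can arrange that the forward orbit of every point of $O$ where $K$ is tangent to $\{r=\delta/3\}$ leaves $\{x\in J'\}$ while $r<\delta/2$. This does not affect i).

Let $H=\{t=\pi,\ |y|<1/5\}$. We now have two facts.

(a) Every forward orbit in $O$ leaves $O$ or reaches $H$.

(b) Every point of $\partial O$ has a half-orbit that, without meeting $J\times\Sigma_{\delta/2}$, leaves $O$ or reaches $H$ at a point with $x\in\partial J'$.

For (b), at a point with $x\in\partial J'$ take the half-orbit along which $x$ does not move towards $J$. At a point with $r=\delta/3$, either a half-orbit leaves $O$ at once or we use the choice of $\rho$.

Consider such a forward segment starting at $q$. On a thin flow box around it, multiply a transversal bump function by a nondecreasing function of the flow time that vanishes shortly before $q$ and has positive derivative at $q$. If the segment ends on $H$, extend by zero beyond $H$. If the flow box overlaps itself, add the sheets. The result is defined near $O$, may jump on $H$, is nondecreasing along $K$ elsewhere, and increases strictly at $q$. Backward segments are treated in the same way, with nonpositive functions.

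By compactness, finite sums give two functions. From (a) we get $g$ with $dg(K)>0$ on $O$. From (b) we get $g_1$, zero near $J\times\Sigma_{\delta/2}$, with $dg_1(K)\ge0$ on $O$ and $dg_1(K)>0$ on $\partial O$. The jumps of $g_1$ lie near $x\in\partial J'$.

By paragraph 2, $\log u+C'g$ increases strictly along all the $K_\theta$ when $C'$ is large. Put
$$f_0=g_1+\chi_0(\log u+C'g).$$
Here $\chi_0$ is zero up to some value and has positive derivative beyond it. We take this value so large that the second term vanishes for $\log u\le\log L+10$. Then $\mathcal N=O\times B_{L'}$ has the required properties for large $L'$. Cut off $f_0$ just outside $\mathcal N$.

*iii)* The wall lies in $\{t=\pi,\ |y|\le1/2\}$. The jump set is at distance more than 5 from $U$ in the coordinates $(x,\log u)$. If $\mathcal R$ is large enough, we can therefore choose the wall and $\chi=\chi(y,x,\log u)$ with derivatives bounded by an absolute constant.

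Near the wall the form is $\lambda$ plus the flattened cylinder, which is independent of $P$ and $L$ and invariant in $x$. Normalize the volume form so that $dt(K_\theta)=1$. By paragraph 2, $v_\theta$ is bounded below and $|d\chi(K_\theta)|$ is bounded above by positive constants independent of $P$ and $L$. So (12) holds with $f=0$, for $\eta$ and $T$ independent of $P$ and $L$. $\square$

## 9. End of the existence proof

Let $\mathfrak R_\varepsilon$ be the set of pairs $(\omega,\Omega)$ at a point for which some covector $\tau$ satisfies $|\tau(K_\theta)-1|<\varepsilon$ for all $\theta$. This is an open differential relation, and its solutions are admissible.

Recall that a relation is *ample* if, in each principal subspace, every component of the relation has the whole subspace as its convex hull. By Gromov's theorem [EM, Chapter 18], a formal solution of an open ample relation is homotopic to a solution, relative to any closed set near which it is already a solution.

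**Lemma 5.** *The relation $\mathfrak R_\varepsilon$ is ample.*

**Proof:** We regard $K_\theta$ as a vector of homogeneous polynomials of degree $2n-2$ in $(\cos\theta,\sin\theta)$. It lies in the kernel of $\Omega_\theta$ on $D=\ker\omega$, and it depends only on $\omega$ and $\Omega|_D$.

We use the following consequence of Kronecker's normal form [Ga, Chapter XII]. The generic kernel of a real matrix pencil has a basis of homogeneous polynomial vectors that are independent at every point of $\mathbb{CP}^1$ and whose coefficients, taken all together, are linearly independent.

If $K\not\equiv0$, the generic kernel on $D$ is a line. So $K=d\cdot e$, where $d$ is the greatest common divisor of the components of $K$, and $e$ has independent coefficients. The polynomials $\tau(K)$ are then exactly the multiples of $d$ of degree $2n-2$. Thus membership of $\mathfrak R_\varepsilon$ depends only on $d$, and it is preserved when $d$ is replaced by a divisor.

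In a principal subspace, $\Omega$ is fixed on a hyperplane. If this hyperplane contains $D$, there is nothing to prove. Otherwise write $D=D'\oplus\mathbb Re_0$, with $\Omega|_{D'}$ fixed. The free variable is
$$l_\theta=e_0\lrcorner\,\Omega_\theta|_{D'}=\cos\theta\,l_1+\sin\theta\,l_2,$$
and $K=p\,e_0+\Pi\,l_\theta$. Here, up to constants, $p$ is the Pfaffian of $\Omega_\theta|_{D'}$, and $\Pi$ is the skew matrix of its Pfaffian cofactors.

Assume that the subspace meets $\mathfrak R_\varepsilon$, and let $d_0$ be the greatest common divisor of $p$ and the entries of $\Pi$. Then the set $\mathcal G=\{l:\ \gcd K=d_0\}$ lies in $\mathfrak R_\varepsilon$. It suffices to show that $\mathcal G$ is dense and that each of its components has full convex hull.

Suppose that $p\not\equiv0$. Then $l\notin\mathcal G$ means that $(\Pi/d_0)\,l$ vanishes at one of the finitely many complex zeros of $p/d_0$. At such a zero, $\Pi/d_0$ is a non-zero skew matrix, so it has rank at least 2. Hence $\mathcal G$ is the complement of finitely many subspaces of codimension at least 2.

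Suppose that $p\equiv0$. Then $\Pi\not\equiv0$, so the generic kernel on $D'$ has a basis $e,e'$ as above. Up to a constant, $\Pi=d_0\,e\wedge e'$ and
$$K=d_0\,\big(l_\theta(e)\,e'-l_\theta(e')\,e\big).$$
The linear map $l\mapsto(l_\theta(e),l_\theta(e'))$ is onto the space of pairs of polynomials of the appropriate degrees, and $\mathcal G$ is the preimage of the open dense cone of coprime pairs.

Every coprime pair $(A,B)$ is joined to $(-A,-B)$ through coprime pairs. Indeed, $\deg K$ is even and $d_0$ has no real zero, so $\deg e+\deg e'$ is odd. Hence $A$ and $B$ have degrees of opposite parity, and we argue as follows.

- Adding to the polynomial of higher degree a multiple of the other is a homotopy through coprime pairs.
- Scaling either polynomial by a positive number, or rotating $\theta$, is also such a homotopy.

Rotation by $\pi$ changes the sign of the polynomial of odd degree only, so these moves do not by themselves give the sign change of both. We therefore use only the following weaker statement, which is all that ampleness requires: *no non-zero linear functional $\Lambda_1(A)+\Lambda_2(B)$ is nonnegative on a component of the coprime pairs.*

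To prove it, let $\deg A>\deg B\ge1$. By separate scaling, both $\Lambda_1(A)$ and $\Lambda_2(B)$ are nonnegative on the component. Replacing $A$ by $A+CB$ shows that $\Lambda_1(CB)=0$ for all $C$ and all $B$ in an open set. So $\Lambda_1=0$.

If $\deg B$ is odd, rotation by $\pi$ gives $\Lambda_2=0$. If $B$ has a real zero, which we may take simple, the connected group $GL^+(2,\mathbb R)$ acting on the variables degenerates $B$, after positive rescaling, to $\pm X^{\deg B-1}Y$ for arbitrary independent linear forms $X,Y$, with the sign fixed by the orientation. Adding multiples of $X$ to $Y$ shows that $\Lambda_2(X^{\deg B})=0$ for all $X$. So $\Lambda_2=0$.

There remains the case in which $B$ has even degree and no real zero on the whole component. We show that it does not occur. We can move a pair of conjugate zeros of $B$ to a real point that is not a zero of $A$, avoiding the zeros of $A$, and then split the double zero into two simple real zeros. This is a path of coprime pairs. So every component contains a pair for which $B$ has a simple real zero.

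Thus each component is an open cone contained in no half-space, and its convex hull is everything. $\square$

**Proof of Theorem 2:** We may assume that $M$ is connected. Take $T$ from Proposition 4, then $m_0,w,a,\varepsilon$ from Proposition 3, then $P,L$ from Propositions 1 and 2, and finally $\mathcal R$.

*Step 1: convex integration.* By Lemma 1 we may assume that $ds\wedge\omega+\Omega$ is complex symplectic. At each point, $(\omega,\Omega)$ is then the sum of a 3-dimensional formal contact circle and of $\Omega^{st}$. Such sums, for a given orientation, form a connected subset of $\mathfrak R_\varepsilon$.

Embed two disjoint copies of $\mathcal R$, the second with its form multiplied by $i$. By paragraph 2 their contact circles solve $\mathfrak R_\varepsilon$, and at $\xi=0$ they are sums of the kind just described. Since $\mathcal R$ is contractible, a homotopy through formal contact circles in $\mathfrak R_\varepsilon$ makes the given one agree with them.

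By Lemma 5 there is a solution $\omega$ of $\mathfrak R_\varepsilon$ with these values on both copies. Adding $i\tau\wedge\omega$ along the homotopy, with $\tau(K_\theta)$ large, shows that $\omega$ represents the given class.

From now on $U,\mathcal N,f_0$ refer to both copies together. By convexity there is a global 1-form $\tau$ with $|\tau(K_\theta)-1|<\varepsilon$, equal to $dt$ near the two walls of $f_0$.

*Step 2: an increasing cut function.* Take a metric with $|\tau|=1$ and a small $r>0$. Choose a maximal $r/4$-separated set in $M\setminus\operatorname{int}\mathcal N$. At each of its points take normal coordinates $(p,t)$ with $dt=\tau$ at the origin.

Let $\chi_0$ vanish on $(-\infty,0]$ and have positive derivative on $(0,\infty)$. For heights $t_j\in[r,2r]$ put
$$f_j=\chi_0\Big(1+\frac tr-\frac{|p|^2}{C^2r^2}\Big)\ \text{ for }t<t_j,\qquad f_j=0\ \text{ for }t>t_j.$$
On the support we have $|p|\le\sqrt3\,Cr$. So if $C$ is large compared with $\max|K_\theta|$, then $df_j(K_\theta)\ge0$, with strict inequality on the ball of radius $r/2$. For small $r$, the disc $W_j=\{t=t_j,\ |p|\le2Cr\}$ is a wall containing the jump set.

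Each $W_j$ can meet only a number of other walls that is bounded independently of $r$. In its chart, each of these, including the walls of $f_0$, has slope $O(r)$, and so excludes an interval of heights of length $O(r^2)$. For small $r$ we can therefore choose the $t_j$ one after another so that all the walls are disjoint.

For large $C'$, the cut function $f=f_0+C'\sum f_j$ vanishes near $U$ and has $df(K_\theta)\ge0$ everywhere. The inequality is strict on a neighbourhood of $M\setminus\operatorname{int}\mathcal N$ that contains the $W_j$.

*Step 3: filling.* For large $C''$, the form $e^{iC''f}\omega$ is a contact circle off the walls, by (1). Condition (12) holds for $C''f$ on the walls of $f_0$, by Proposition 4. It holds on the $W_j$ if we first take their collars thin and then $C''$ large.

Lemma 4 and Proposition 3 now give an admissible form in the given class, unchanged on $U$, that is a contact circle outside $k$ disjoint holes, for some $k$.

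By Proposition 4, we can deform it in each copy of $U$ to contain $k$ copies of $P\times B_L$. Proposition 2 then fills all the holes. We obtain a contact circle on $M\,\#\,k(\mathbb S^1\times\mathbb S^{4n-2})$, and a formal cobordism to it from $M$ consisting of $k$ one-handles.

By Lemma 3 we can attach $k$ two-handles that cancel them. The total cobordism is diffeomorphic to $M\times[0,1]$ relative to its lower end, it is formal, and its upper end carries a contact circle. Its form $\hat\Omega$ is the required homotopy of formal contact circles. $\blacksquare$

This also finishes the proof of Theorem 1.

## 10. Examples in higher dimensions

**Corollary 1.** *A closed 7-manifold carries a contact circle if and only if it is orientable and spin.*

**Proof:** The condition is necessary because $Sp(2)$ is connected and simply connected. Conversely, a closed spin 7-manifold has an $SU(2)$-structure [FKMS], that is, its tangent bundle is the sum of a trivial bundle of rank 3 and a quaternionic line bundle. So Theorem 1 applies. $\square$

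**Corollary 2.** *Every closed stably parallelizable manifold of dimension $4n-1$ carries a contact circle. In particular, this holds for all tori, homotopy spheres, products of spheres and compact Lie groups of these dimensions.*

**Proof:** The bundle $TM\oplus\mathbb R$ is trivial of rank $4n$. $\square$

The contact circles obtained here are not claimed to be invariant, taut or round in the sense of [Z]. For contact $p$-spheres with $p\ge2$ in dimension at least 7, the corresponding existence problem is not settled by this paper, since paragraphs 7 and 9 rely on the rotation $\omega\mapsto e^{if}\omega$.
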